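\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\av}[1]{\langle #1\rangle}
\def\sg{\sigma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[The bilinear embedding theorem for rectangles]{The bilinear embedding theorem for rectangles and the sharp bi-parameter $A_2$ exponent}
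\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be an $A_2$ weight with respect to the rectangles of $\R^{d_1}\times\R^{d_2}$, and let $\Delta_R$ be the bi-parameter martingale difference on a dyadic rectangle $R$. We prove that
$$
\sum_R\frac{\|\Delta_Rf\|_1\|\Delta_Rg\|_1}{|R|}
\le C[w]_{A_2}^{5/4}\log^9(e+[w]_{A_2})\|f\|_{L^2(w)}\|g\|_{L^2(w^{-1})}.
$$
As a consequence, the double Hilbert transform and all paraproduct-free Journ\'e operators obey the same bound on $L^2(w)$. The exponent $5/4$ is the best possible.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
This paper determines the sharp power of the $A_2$ characteristic for cancellative bi-parameter singular integrals. We begin with notation. A rectangle is a product $R=I\times J$ of cubes $I\subset\R^{d_1}$ and $J\subset\R^{d_2}$. We write $\av{f}_R$ for the average of $f$ over $R$ and, for a weight $w$, we put
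$$
[w]_{A_2}:=\sup_R\av{w}_R\av{w^{-1}}_R.
$$
Fix an integer $\kappa\ge1$. For $\nu=1,2$, let $\cD_\nu$ consist of every $\kappa$-th generation of a dyadic grid in $\R^{d_\nu}$. Children are always taken in $\cD_\nu$. Set
$$
\Delta_If:=\sum_{I'\text{ child of }I}\big(\av{f}_{I'}-\av{f}_I\big)1_{I'},
\qquad
\Delta_{I\times J}:=\Delta_I\otimes\Delta_J.
$$
We study the best constant in the bilinear embedding
\begin{equation}\label{1.1}
\sum_{R\in\cD_1\times\cD_2}\frac{\|\Delta_Rf\|_1\|\Delta_Rg\|_1}{|R|}
\le c_1\|f\|_{L^2(w)}\|g\|_{L^2(w^{-1})}.
\end{equation}
By duality, $c_1$ bounds the norm on $L^2(w)$ of every operator
\begin{equation}\label{1.2}
\sum_{R\in\cD_1\times\cD_2}\Delta_RS_R\Delta_R,
\end{equation}
where the kernel of $S_R$ is bounded in modulus by $|R|^{-1}1_{R\times R}$. Haar multipliers are the simplest examples.

For cubes, embedding theorems are well understood. Nazarov, Treil and Volberg \cite{NTV} introduced the bilinear one in their study of Haar multipliers. Hyt\"onen \cite{Hy2} reproved it by the parallel corona decomposition of Lacey, Sawyer, Shen and Uriarte-Tuero, and Tanaka \cite{Ta} carried that argument over to three functions. The best known result of this theory is the $A_2$ theorem, due to Petermichl \cite{Pe} for the Hilbert transform $H$ and to Hyt\"onen in general.

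\begin{proposition}[{\rm\cite{Hy1}}]\label{prp1.1}
Every Calder\'on--Zygmund operator $T$ on $\R^d$ satisfies
$$
\|T\|_{L^2(w)\to L^2(w)}\le C_T\sup_{Q\ \mathrm{cube}}\av{w}_Q\av{w^{-1}}_Q.
$$
\end{proposition}

In two parameters, weighted estimates go back to R.~Fefferman and Stein \cite{FS}, but the sharp dependence on the weight has remained open. Proposition \ref{prp1.1}, used once in each variable, gives the bound $C[w]_{A_2}^2$ for the double Hilbert transform $H\otimes H$. We know of no smaller exponent in the literature. For operators which are not tensor products, Barron and Pipher \cite{BP} obtain a larger power.

The one-parameter tools do not carry over. Sparse domination in its usual form fails for rectangles \cite{BCOR,Hu}. The embedding theorem for rectangles of Tanaka and Yabuta \cite{TY} requires $\sum_i1/p_i>1$, which excludes $L^2\times L^2$. For the strong maximal operator, Lerner \cite{Le} recently showed that the linear bound fails by at least a factor $\sqrt{\log[w]_{A_2}}$, and Ombrosi and Rey \cite{OR} improved on the iterated bound.

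Singular integrals are tied to \eqref{1.1} by Martikainen's representation theorem. Following \cite{OPS}, a Journ\'e operator $T$ is called paraproduct-free if $T$ and $T^*$ annihilate the functions $1\otimes f_2$ and $f_1\otimes1$. Examples are $H\otimes H$ and tensor products of Riesz transforms.

\begin{proposition}[{\rm\cite{Ma}; see also \cite{OPS}}]\label{prp1.2}
Let $T$ be a paraproduct-free Journ\'e operator. Then, for some $\delta>0$,
$$
\av{Tf,g}=C_T\,\E\sum_{k\in\{0,1,\dots\}^4}2^{-\delta\max k}\av{S^kf,g}.
$$
Here $\E$ is an average over pairs of dyadic grids, and $S^k$ is a cancellative bi-parameter shift of complexity $k$. In particular, $S^k$ is a sum of $\kappa^2$ operators of the form \eqref{1.2} with $\kappa=1+\max k$.
\end{proposition}

Our main result is the following.

\begin{theorem}\label{thm1.3}
The bilinear embedding \eqref{1.1} holds with
$$
c_1\le C[w]_{A_2}^{5/4}\big(\kappa+\log[w]_{A_2}\big)^9,
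$$
where $C$ depends only on $d_1$ and $d_2$.
\end{theorem}

It yields the first part of the next theorem. The second part shows that the exponent cannot be lowered in either statement.

\begin{theorem}\label{thm1.4}
\begin{enumerate}
\item[{\rm(a)}]
Every paraproduct-free Journ\'e operator $T$ satisfies
$$
\|T\|_{L^2(w)\to L^2(w)}\le C_T[w]_{A_2}^{5/4}\log^9(e+[w]_{A_2}).
$$
\item[{\rm(b)}]
There are weights on $\R^2$, with $[w]_{A_2}$ arbitrarily large, for which
$$
\|H\otimes H\|_{L^2(w)\to L^2(w)}\ge c[w]_{A_2}^{5/4}.
$$
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm1.3} starts from an analogue of the parallel corona argument of \cite{Hy2,Ta}. There one asks which of two stopping parents of a cube is the smaller. We ask this in each variable, which gives four cases. In each case we estimate $f$ and $g$ separately. With $A=[w]_{A_2}$, and up to logarithms, the squares of the two constants are either $\sqrt A$ and $A$, or $\sqrt{aA}$ and $\sqrt{bA}$ with $ab\le A$. Their product is at most $A^{3/2}$, and this gives $A^{1/2}A^{3/4}=A^{5/4}$.

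\begin{remark}\label{rem1.5}
We have not optimized the power of the logarithm, and we do not know whether it can be removed. Operators with paraproduct parts, and the case of three or more parameters, are not treated here.
\end{remark}

Throughout, $C$ and $c$ are positive constants that depend only on the dimensions and may vary from line to line. Functions are real-valued.

\section{Proof of Theorem \ref{thm1.3}}\label{sec2}
In this section we reduce Theorem \ref{thm1.3} to Proposition \ref{prp2.2}, which is proved in Section \ref{sec3}.

Put $A:=[w]_{A_2}$ and $\sg:=w^{-1}$. Let $M$ be the maximal operator over all rectangles. Buckley's theorem \cite{Bu}, used in each variable, gives $\|M\|_{L^2(\rho)}\le C[\rho]_{A_2}^2$. We can therefore fix a power of two $L$, comparable to $2^{\kappa(d_1+d_2)}A^2$, such that every cube has at most $L$ children and $L\ge2\|M\|_{L^2(w)}+2\|M\|_{L^2(\sg)}$. Set
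$$
\ell:=\log_2L,\qquad n:=L^2,\qquad\beta:=200\ell.
$$

Fix $X=X_1\times X_2\in\cD_1\times\cD_2$ and a large integer $N$. From now on we consider only rectangles $I\times J\subset X$ whose sides lie $t$ and $s$ generations below $X_1$ and $X_2$, with $0\le t,s\le N$. We call $t$ the \emph{column} and $s$ the \emph{row} of the rectangle, and we write $R_{t,s}(x)$ for the one containing $x$. Let $\cR$ be the family of those with $t,s<N$. It suffices to estimate the part of \eqref{1.1} with $R\in\cR$, uniformly in $X$ and $N$.

\subsection*{One-parameter estimates}
Let $K\ge1$. A family $\cI$ of cubes is \emph{$K$-packed} for a weight $\rho$ if, for every cube $I_0$,
$$
\sum_{k\in\Z}2^k\Big|\bigcup\{I\in\cI:\,I\subset I_0,\ 2^k<\av{\rho}_I\le2^{k+1}\}\Big|\le K\rho(I_0).
$$
Each of the following conditions, with $a\ge1$, implies this with $K=Ca$:
\begin{align}
&\av{\rho}_I\le a\exp\av{\log\rho}_I\quad\text{for all }I\in\cI;\label{2.1}\\
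&\big|\log_2\av{\rho}_I-\log_2\av{\rho}_{I'}\big|\le a\quad\text{for all }I\subset I'\text{ in }\cI.\label{2.2}
\end{align}
Indeed, \eqref{2.1} gives $\av{\rho}_I\le a\av{\sqrt\rho}_I^2$, and we apply the $L^2$ bound of the dyadic maximal operator to $\sqrt\rho\,1_{I_0}$. Under \eqref{2.2}, at most $Ca$ values of $k$ occur inside each maximal cube.

The next lemma uses the familiar passage to weighted martingale differences; compare \cite{NTV,TV}.

\begin{lemma}\label{lem2.1}
Let $\cI$ be $K$-packed for $\rho$, and let $\psi_I=\Delta_I\psi_I$ take values in $(\R^m,|\cdot|_\infty)$, where $m\le L$. Then
$$
\int\Big|\sum_{I\in\cI}\psi_I\Big|_\infty^2\rho\le C\ell K\sum_{I\in\cI}\|\psi_I\|_\infty^2\,\rho(I).
$$
\end{lemma}

\begin{proof}
Let $\int|h|_1^2\rho=1$. Denote by $\av{h}^\rho_I$ and $\Delta^\rho_Ih$ the averages and differences with respect to $\rho$. Then
$$
\int\psi_I\cdot h\,\rho=\int\psi_I\cdot(\Delta_I^\rho h)\,\rho+\av{h}_I^\rho\cdot\int\psi_I\,\Delta_I\rho.
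$$
By duality and the Cauchy--Schwarz inequality, it is enough to show that
$$
\sum_I\int|\Delta^\rho_Ih|_1^2\rho\le C\ell,
\qquad
\sum_{I\in\cI}\big(\av{|h|_1}^\rho_I\big)^2\frac{\|\Delta_I\rho\|_1^2}{\rho(I)}\le CK.
$$
Let $r=1+1/\ell$, so that $|\cdot|_r\le|\cdot|_1\le2|\cdot|_r$. By \cite{BCL}, the function $|y|_r^2$ exceeds its tangent plane at $y_0$ by at least $(r-1)|y-y_0|_r^2$. Telescoping gives the first estimate.

For the second, the Cauchy--Schwarz inequality gives
$$
\frac{\|\Delta_I\rho\|_1^2}{\rho(I)}
\le4\sum_{I'}|I'|\big(\av{\rho}_{I'}^{1/2}-\av{\rho}_I^{1/2}\big)^2
=8\av{\rho}_I^{1/2}\Big(|I|\av{\rho}_I^{1/2}-\sum_{I'}|I'|\av{\rho}_{I'}^{1/2}\Big),
$$
where $I'$ runs over the children of $I$. The last brackets are nonnegative and telescope. Hence the cubes of $\cI$ with $2^k<\av{\rho}_I\le2^{k+1}$ that lie in one such cube $I_1$ contribute at most $C2^k|I_1|$. So the numbers $\|\Delta_I\rho\|_1^2/\rho(I)$ form a $\rho$-Carleson sequence with constant $CK$, and the Carleson embedding theorem applies.
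\end{proof}

A \emph{sum over} $\cF\subset\cR$ is a function $F=\sum_{R\in\cF}F_R$ with $F_R=\Delta_RF_R$. Let $F_s$ be the sum of its terms of row $s$. Let $|F|_s(x)$ be the maximum of $|F_s(x_1,\cdot)|$ over the cube of generation $s$ containing $x_2$. Put
$$
S_2F:=\Big(\sum_s|F|_s^2\Big)^{1/2},
\qquad
\cE_\rho(F):=\sum_{R\in\cF}\|F_R\|_\infty^2\,\rho(R),
$$
and define $S_1F$ in the same way from the columns.

We say that the rows of $\cF$ are $K$-packed for $\rho$ if, for every $J$, the family $\{I:\,I\times J\in\cF\}$ is $K$-packed for $x_1\mapsto\av{\rho(x_1,\cdot)}_J$. In that case Lemma \ref{lem2.1} gives
\begin{equation}\label{2.3}
\|S_2F\|_{L^2(\rho)}^2\le C\ell K\,\cE_\rho(F).
\end{equation}
The same holds for columns and $S_1$. If $M\rho\le CL\rho$, then the sections and the partial averages of $\rho$ satisfy \eqref{2.1} with $a=CL$. Two applications of the lemma give the crude bound
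\begin{equation}\label{2.4}
\|F\|_{L^2(\rho)}^2\le C\ell L\|S_2F\|_{L^2(\rho)}^2\le CL^3\cE_\rho(F).
\end{equation}
Finally, the choice $F_R=\rho(R)^{-1}\|\Delta_Rf\|_1\,\Delta_R(\sgn\Delta_Rf)$ gives
\begin{equation}\label{2.5}
\int Ff=\sum_{R\in\cF}\frac{\|\Delta_Rf\|_1^2}{\rho(R)},
\qquad
\cE_\rho(F)\le16\int Ff.
\end{equation}

\subsection*{The key proposition}
For a weight $\mu$ with $M\mu\le L\mu$, put
$$
\phi_\mu(Q):=\log_2\essinf_Q\mu,
\quad\text{so that}\quad
\phi_\mu(Q)\le\log_2\av{\mu}_Q\le\phi_\mu(Q)+\ell.
$$
The function $\phi_\mu$ does not decrease when $Q$ shrinks. It grows by at most $2\ell$ when one side is replaced by a child. Moreover,
\begin{equation}\label{2.6}
\Big|\bigcup\{J'\subset J:\,\phi_\mu(I\times J')\ge\phi_\mu(I\times J)+z\}\Big|\le2^{\ell-z}|J|,
\end{equation}
and similarly in the first variable.

A family $\cF$ is \emph{flat in the second variable} for $\mu$ if
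$$
\phi_\mu(I''\times J)\le\phi_\mu(I''\times J')+\beta
$$
whenever $I\times J\subset I'\times J'$ belong to $\cF$ and $I\subset I''\subset I'$.

\begin{proposition}\label{prp2.2}
Let $M\mu\le L\mu$ and $\mu\le2^{2n}$. Let $\cF\subset\cR$ have union $\Omega$, and suppose that, for some real $c_0$,
\begin{equation}\label{2.7}
0\le\phi_\mu(R)<n,\qquad\big|\log_2\av{\sg}_R-\phi_\mu(R)-c_0\big|\le3\ell,\qquad R\in\cF.
\end{equation}
Then, for every sum $F$ over $\cF$, there are a set $B\subset\Omega$ with $\mu(B)\le CL^{-10}\mu(\Omega)$ and a function $\Pi\ge0$ such that
$$
F^2\le\Pi+CL^{-10}\frac{\cE_\mu(F)}{\mu(\Omega)}\quad\text{on }\Omega\setminus B,
\qquad
\int\Pi\,\sg\le CD\,\cE_\sg(F).
$$
Here one can take
\begin{enumerate}
\item[{\rm(a)}] $D=\ell^8A$ in all cases;
\item[{\rm(b)}] $D=\ell^5(K+\sqrt{AK})$ if $\cF$ is flat in the second variable for $\mu$ and its rows are $K$-packed for $\sg$.
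\end{enumerate}
Part {\rm(b)} also holds with the two variables exchanged.
\end{proposition}

\subsection*{Deduction of the theorem}
Let $\|f\|_{L^2(w)}=\|g\|_{L^2(\sg)}=1$. We use the factorization algorithm of \cite{CJR}. The sublinear operator $\mathcal Mh:=Mh+wM(\sg h)$ has norm at most $L/2$ on $L^2(\sg)$. Put
$$
v:=\sum_{k\ge0}L^{-k}\mathcal M^k(|g|+|f|w),\qquad u:=\sg v.
$$
Then
$$
|f|\le u,\quad|g|\le v,\quad Mu\le Lu,\quad Mv\le Lv,\quad\int uv\le16.
$$
Since $\sg=u/v$, these bounds and Jensen's inequality give
\begin{equation}\label{2.8}
L^{-1}\av{u}_R\le\av{\sg}_R\av{v}_R\le L\av{u}_R.
\end{equation}

Give $R=I\times J\in\cR$ the \emph{label} $(i,j):=(\lfloor\phi_u(R)\rfloor,\lfloor\phi_v(R)\rfloor)$. Let $J^u$ be the largest $J'\supset J$ with $\phi_u(I\times J')\ge i$, and let $J^v$ be the largest $J'\supset J$ with $\phi_v(I\times J')\ge j$. Let $J^*$ be the smaller of the two. We say that $R$ is of \emph{type $u$} in the second variable if $J^v\subset J^u$, and of \emph{type $v$} otherwise. Types in the first variable are defined in the same way.

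Call $R$ \emph{exceptional} if, for some $I'\supset I$,
\begin{equation}\label{2.9}
\phi_u(I'\times J)\ge\max\{i-n,\ \phi_u(I'\times J^*)+\beta\},
\end{equation}
or if one of the three analogous conditions holds, obtained by replacing $(u,i)$ with $(v,j)$, by exchanging the variables, or both.

We first dispose of the exceptional rectangles. Let $B_{ij}$ be the union of those with label $(i,j)$, and let $O_{ij}:=\{u\ge2^i,\,v\ge2^j\}$. We claim that
\begin{equation}\label{2.10}
|B_{ij}|\le Cn2^{\ell-\beta}|O_{ij}|.
\end{equation}
Fix an integer $k\in[i-n,i]$. For $y\in X$, let $s(y)$ be the first row in which $R_{N,s}(y)\subset O_{ij}$ up to a null set. Let $t(y)$ be the last column with $\phi_u(R_{t,s(y)}(y))<k+1-\beta$. Let $Y_k$ be the set where both are defined and $\phi_u(R_{t(y),N}(y))\ge k$. For fixed $y_1$, $s(y)$ is a stopping time in $y_2$, and $t(y)$ is known at that time. So \eqref{2.6} gives $|Y_k|\le2^{\ell+1-\beta}|O_{ij}|$.

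Suppose now that \eqref{2.9} holds and $y\in R$. Take $k=\lfloor\phi_u(I'\times J)\rfloor$. Then $s(y)$ is at most the generation of $J^*$, so $t(y)$ is at least the generation of $I'$. Hence $y\in Y_k$. The other three conditions are symmetric, and \eqref{2.10} follows.

On at least half of each rectangle with label $(i,j)$ we have $u\le4L2^i$. Therefore
$$
u(B_{ij})\le4\|M\|_{L^2(u)}^2\,u\big(B_{ij}\cap\{u\le4L2^i\}\big)\le CL^52^i|B_{ij}|.
$$
By \eqref{2.4} and \eqref{2.5} with $\rho=u$, the exceptional rectangles with this label satisfy
$$
\sum_R\frac{\|\Delta_Rf\|_1^2}{|R|}\le2L2^i\sum_R\frac{\|\Delta_Rf\|_1^2}{u(R)}\le CL^42^iu(B_{ij})\le CL^94^i|B_{ij}|.
$$
The same holds for $g$ with $4^j$. By \eqref{2.10}, all exceptional rectangles together contribute to \eqref{1.1} at most $C\sum_{i,j}2^{i+j}|O_{ij}|\le C\int uv\le C$.

We divide the remaining rectangles into at most $C\ell$ classes, according to their two types and to the power of two $a\in[1,A]$ for which
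$$
a\le\av{\sg}_R\exp\big(-\av{\log\sg}_R\big)<2a.
$$
Then $\av{w}_R\exp(-\av{\log w}_R)\le A/a$. For a class $\cG$ put
$$
T_f:=\sum_{R\in\cG}\frac{\|\Delta_Rf\|_1^2}{\sg(R)},
\qquad
T_g:=\sum_{R\in\cG}\frac{\|\Delta_Rg\|_1^2}{w(R)}.
$$
The contribution of $\cG$ to \eqref{1.1} is at most $(AT_fT_g)^{1/2}$. We shall show that
\begin{equation}\label{2.11}
T_f\le C\ell D,\qquad
D:=\begin{cases}
\ell^6\sqrt A&\text{if both types are }u,\\
\ell^5\sqrt{aA}&\text{if exactly one type is }u,\\
\ell^8A&\text{if neither type is }u.
\end{cases}
\end{equation}
By symmetry, $T_g$ obeys the same bound with $v$ and $A/a$ in place of $u$ and $a$. In all cases $T_fT_g\le C\ell^{16}A^{3/2}$. Summing over the classes gives $c_1\le C\ell^9A^{5/4}$, which is the theorem.

To prove \eqref{2.11}, fix $p,j\in\Z$. Let $\cF$ consist of the rectangles of $\cG$ whose label is $(i,j)$ with $pn\le i<(p+1)n$. Put
$$
\lambda:=2^{pn},\qquad\mu:=\min(u/\lambda,2^{2n}).
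$$
Then $M\mu\le L\mu$. On every rectangle containing a member of $\cF$ we have $\phi_\mu=\phi_u-pn$. So \eqref{2.7} follows from \eqref{2.8}.

Suppose that the type in the second variable is $u$. Let $I\times J\subset I'\times J'$ belong to $\cF$, and let $I\subset I''\subset I'$. Since $\phi_v(I\times J')\ge j$, we have $J'\subset J^v=J^*$. Also $\phi_u(I''\times J)\ge pn$. As $I\times J$ is not exceptional,
$$
\phi_u(I''\times J)<\phi_u(I''\times J^*)+\beta\le\phi_u(I''\times J')+\beta.
$$
Thus $\cF$ is flat in each variable in which the type is $u$.

By Jensen's inequality and \eqref{2.1}, the rows and the columns of $\cF$ are $Ca$-packed for $\sg$. If $\cF$ is flat in the first variable, then its rows are $C\ell$-packed, by \eqref{2.7} and \eqref{2.2}. Hence Proposition \ref{prp2.2} applies with the value of $D$ in \eqref{2.11}.

Choose $F$ as in \eqref{2.5} with $\rho=\sg$, and put $T:=\int Ff$. By \eqref{2.8} and \eqref{2.4},
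$$
\lambda\cE_\mu(F)\le\cE_u(F)\le CL^22^jT,\qquad\|F\|_{L^2(u)}^2\le CL^52^jT.
$$
We also need the reverse H\"older inequality $\av{u^{1+\epsilon}}_R\le2\av{u}_R^{1+\epsilon}$ with $\epsilon=c/L$. It is proved for cubes in \cite{HP}, and it passes to rectangles by dilating the two variables separately. Then \eqref{2.4} applies to $u^{1+\epsilon}$ and gives
$$
\|F\|_{L^2(u^{1+\epsilon})}^2\le CL^52^j(\lambda2^n)^\epsilon T.
$$

Split $\Omega$ into
$$
\Omega_2:=\Omega\cap\{u>\lambda2^{2n}\},\quad
\Omega_1:=(\Omega\setminus\Omega_2)\cap\{v>L^{10}2^j\},\quad
\Omega_0:=\Omega\setminus(\Omega_1\cup\Omega_2).
$$
On $\Omega_0$ we have $|f|\le u=\lambda\mu$. Use Proposition \ref{prp2.2} on $\Omega_0\setminus B$, and use the two norm bounds for $F$ on the rest of $\Omega$. We obtain
$$
T\le C(DT)^{1/2}\|f1_{\Omega_0}\|_{L^2(w)}+C\big(L^52^j\,T\,e_{p,j}\big)^{1/2},
$$
where
$$
e_{p,j}:=L^{-10}\lambda\mu(\Omega)+u(\Omega_1)+\int_{\Omega_2}u\,(\lambda2^n/u)^\epsilon.
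$$
On $\Omega$ we have $u\ge\lambda$ and $v\ge2^j$. So each point lies in $\Omega_0$ for at most $C\ell$ pairs $(p,j)$. Summing geometric series, first in $p$ and then in $j$, we also get
$$
\sum_{p,j}2^je_{p,j}\le C\big(L^{-10}+2^{-\epsilon n}\big)\int uv\le CL^{-10}.
$$
Hence $T_f=\sum_{p,j}T\le C\ell D$, which is \eqref{2.11}.

\section{Proof of Proposition \ref{prp2.2}}\label{sec3}
By homogeneity we may assume that $\cE_\mu(F)=L^{20}\mu(\Omega)$. The pointwise bound to be proved is then $F^2\le\Pi+CL^{10}$. We write $\phi=\phi_\mu$ and, when $x$ is fixed, $\phi(t,s)=\phi(R_{t,s}(x))$.

\subsection*{Windows}
Let $\cU\subset\cR$ be a family which contains, with each rectangle, all larger ones. For $s<N$, let $\tau(s)=\tau(s,x)$ be the first column $t$ with $R_{t,s}(x)\notin\cU$, and put
$$
Q_s=Q_s(x):=R_{\tau(s),s}(x).
$$
The function $\tau$ is nonincreasing. For each $s$, the rectangles $Q_s$ partition $X$.

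We attach to each point some disjoint intervals of rows, called its \emph{windows}. We proceed by induction on $s$. A point is \emph{free} at row $s$ if $s$ lies in none of the windows it has opened so far. A rectangle $Q=Q_s$ is a \emph{track} if $Q\subset\Omega$, $\tau(s)\ge1$, and the free points of $Q$ have $\mu$-measure greater than $L^{-40}\mu(Q)$. Every free point of a track opens the window $[s,e)$, where $e\le N$ is the first row with
$$
\phi(\tau(s),e)\ge\phi(Q)+\beta.
$$
Such a window is \emph{complete}. If there is no such row, we put $e=N$. All windows of a point, except possibly the last, are complete.

Let $G$ be the part of $F$ over some subfamily of $\cF\cap\cU$. For $r\ge s$, the functions $G_r$ and $|G|_r$ do not depend on $x_1$ inside $Q_s$. In particular, $|G|_s$ is constant on $Q_s$. It vanishes there unless $Q_s\subset\Omega$ and $\tau(s)\ge1$. For a window $W$ put $V_G(W):=\sum_{s\in W}|G|_s^2$.

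\begin{lemma}\label{lem3.1}
Outside a set of $\mu$-measure at most $CL^{-12}\mu(\Omega)$, the following hold.
\begin{enumerate}
\item[{\rm(i)}] The point has at most $3n$ windows and lies in at most $L^{54}$ tracks.
\item[{\rm(ii)}] If $[s,e)$ is a complete window, then $\phi(t,e)\ge\phi(t,s)+\beta/2$ for all $t\ge\tau(s)$.
\item[{\rm(iii)}] For every interval $Z$ of rows,
$$
\Big|\sum_{s\in Z}G_s\Big|\le C\sqrt\ell\sum_{W:\,W\cap Z\ne\emptyset}V_G(W)^{1/2}+CL^3.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For fixed $x_1$, the windows open and close at stopping times in $x_2$. By \eqref{2.6}, each is completed with conditional Lebesgue probability at most $1/2$. Since $1\le\mu\le2^{2n}$ on $\Omega$, the points with more than $k$ windows have $\mu$-measure at most $2^{2n-k}\mu(\Omega)$. The number of windows therefore has $\mu$-integral at most $Cn\mu(\Omega)$. By the definition of a track,
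\begin{equation}\label{3.1}
\sum_{Q\text{ track}}\mu(Q)\le CL^{42}\mu(\Omega).
\end{equation}
Both assertions follow.

(ii) Let $Q=I\times J$ be a track, and let $J'\subset J$ be maximal with $\phi(I\times J')\ge\phi(Q)+\beta$. If $I'\subset I$ violates the claim, then $\av{\mu}_{I'\times J'}\le2^{\ell+\beta/2}\av{\mu}_{I'\times J}$. Summing over the maximal such $I'$ gives
$$
\mu\Big(\bigcup I'\times J'\Big)\le2^{\ell+\beta/2}\av{\mu}_Q|I\times J'|\le2^{2\ell-\beta/2}\mu(I\times J').
$$
Now sum over $J'$ and $Q$, and use \eqref{3.1}.

(iii) By \eqref{2.3}, $\|S_2G\|_{L^2(\mu)}^2\le CL^{22}\mu(\Omega)$. So we may discard the set where $(S_2G)^2>L^{34}$.

Let $\chi_s$ be the indicator of the event that $s$ lies in no window. For fixed $x_1$, the sum $\sum_s\chi_sG_s$ is a martingale transform in $x_2$. By the definition of a track,
$$
\sum_s\int\chi_s|G|_s^2\,\mu\le L^{-40}\|S_2G\|_{L^2(\mu)}^2.
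$$
Apply Lemma \ref{lem2.1} and the weighted maximal inequality on each section. The largest partial sum of $\sum_s\chi_sG_s$ then has squared norm at most $CL^{-14}\mu(\Omega)$ in $L^2(\mu)$. We discard the set where it exceeds $1$ in modulus.

Inside the windows we use an exponential martingale as in \cite{CWW}, together with the method of mixtures \cite{PKL}. On a track $Q=I\times J$ of row $s$, put
$$
Y_r:=\sum_{s\le r'<r}G_{r'},\qquad V_r:=\sum_{s\le r'<r}|G|_{r'}^2.
$$
These are functions of $x_2\in J$. By Hoeffding's lemma, $\exp(\xi Y_r-\xi^2V_r/2)$ is a supermartingale for Lebesgue measure, for every real $\xi$. Averaging over a standard Gaussian $\xi$ shows that
$$
(1+V_r)^{-1/2}\exp\frac{Y_r^2}{2(1+V_r)}
$$
is a supermartingale starting at $1$.

Consider the maximal cubes $J'$, of generation $r\le e$, on which it exceeds $2^{2\beta}$. They cover at most $2^{-2\beta}|J|$, and $\av{\mu}_{I\times J'}\le2^{\beta+2\ell}\av{\mu}_Q$ for each of them. So the rectangles $I\times J'$ have total $\mu$-measure at most $2^{2\ell-\beta}\mu(Q)$, and by \eqref{3.1} we may discard them all. At the remaining points, $Y_r^2\le C\ell(1+V_G(W))$ throughout each window $W$, including $r=e$. Together with (i), this proves (iii).
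\end{proof}

For $1\le i\le n$ let $\cU^i:=\{R\in\cR:\,\phi(R)<i\beta\}$, with associated objects $\tau^i$ and $Q^i_s$. Let $F^i$ be the part of $F$ with $(i-1)\beta\le\phi(R)<i\beta$, and let $F^{\le i}:=F^1+\dots+F^i$. From now on, $\cU$ denotes the family of all rectangles containing a member of $\cF$.

We apply Lemma \ref{lem3.1} to the pairs $(\cU,F)$, $(\cU^i,F^i)$ and $(\cU^i,F^{\le i})$. We also apply it with the variables exchanged, which produces \emph{column windows}. Let $B$ be the union of these at most $Cn$ exceptional sets. Then $\mu(B)\le CL^{-10}\mu(\Omega)$. All statements below about a point $x$ refer to $x\in\Omega\setminus B$.

\subsection*{Use of the $A_2$ condition}
If $E\subset P$ and $|E|\ge|P|/4$, then
\begin{equation}\label{3.2}
\sg(P)\le16A\,\sg(E).
\end{equation}
For $Q=R_{t,s}(x)$ define the following functions of $x\in Q$:
$$
m_1(Q):=\phi(N,s)-\phi(Q),\qquad m_2(Q):=\phi(t,N)-\phi(Q),
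$$
$$
m_0(Q):=\phi(N,N)-\phi(Q),\qquad m(Q):=(1+m_1(Q))(1+m_2(Q)).
$$
We claim that
\begin{equation}\label{3.3}
\int_Q\big(m(Q)+m_0(Q)\big)\sg\le C\ell^2A\,\sg(Q).
\end{equation}

Let $Q=I\times J$. Construct principal cubes in $I$, starting from $I$ and stopping each time $\phi(\,\cdot\times J)$ has grown by $\ell+1$. By \eqref{2.6}, each principal cube has at least half of its measure outside the next ones. At each point, $1+m_1$ is at most $C\ell$ times the number of principal cubes containing it. Do the same in $J$. The products $P$ of principal cubes then have pairwise disjoint subsets of measure at least $|P|/4$, and $m\le C\ell^2\sum_P1_P$. Now use \eqref{3.2}. For $m_0$, argue in the same way along the filtration which first refines $I$ to generation $N$ and then refines $J$.

\subsection*{A single level}
By \eqref{2.7}, \eqref{2.2} and \eqref{2.3},
\begin{equation}\label{3.4}
\sum_i\big(\|S_1F^i\|_{L^2(\sg)}^2+\|S_2F^i\|_{L^2(\sg)}^2\big)\le C\ell^2\cE_\sg(F).
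\end{equation}
Call a row $s$ \emph{active} at level $i$ if $|F^i|_s(x)\ne0$. In that case $\phi(N,s)\ge(i-1)\beta$ and $\phi(Q^i_s)\le i\beta+2\ell$. A \emph{cell} of level $i$ is a window for $\cU^i$ which contains an active row. Let $K_i$ be the number of these cells, and let $s_1<\dots<s_{K_i}$ be their first rows.

Lemma \ref{lem3.1}(ii), applied in the column $N$ to the cells numbered $2,\dots,k-1$, gives
\begin{equation}\label{3.5}
\phi(N,s_k)\ge(i-1)\beta+(k-2)\beta/2,\qquad k\ge2.
\end{equation}
Let $s$ be an active row of the $k$-th cell. Since $\tau^i$ is nonincreasing, Lemma \ref{lem3.1}(ii) also applies to the later complete cells in the column $\tau^i(s)$. Hence
\begin{equation}\label{3.6}
1+m_1(Q^i_s)\ge k/5,\qquad1+m_2(Q^i_s)\ge(K_i+1-k)/2.
\end{equation}

Note that $\sum_k(k(K_i+1-k))^{-1/2}\le C$. By Lemma \ref{lem3.1}(iii) and the Cauchy--Schwarz inequality, for every interval $Z$ of rows,
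\begin{equation}\label{3.7}
\Big|\sum_{s\in Z}F^i_s\Big|^2\le C\Pi^i_2+CL^6,
\qquad
\Pi^i_2:=\ell\sum_sm(Q^i_s)^{1/2}|F^i|_s^2.
\end{equation}
Let $\Pi^i_1$ be the corresponding majorant for intervals of columns. Since $|F^i|_s$ is constant on $Q^i_s$, \eqref{3.3} and \eqref{3.4} give
\begin{equation}\label{3.8}
\sum_i\int(\Pi^i_1+\Pi^i_2)\,\sg\le C\ell^4\sqrt A\,\cE_\sg(F).
\end{equation}

\subsection*{Proof of (b)}
Put $k_0:=\lceil\sqrt{AK}\,\rceil$, and consider the windows for $\cU$. If $x$ has at most $k_0$ column windows, then Lemma \ref{lem3.1}(iii) gives $F^2\le C\ell k_0(S_1F)^2+CL^6$.

Otherwise, let $t_0$ be the first column of the $(k_0+1)$-th column window, counted from the last. Let $s_0\ge1$ be the first row with $R_{t_0,s_0}(x)\notin\cU$. No term of $F$ at $x$ has both $t\ge t_0$ and $s\ge s_0$. Therefore
$$
F(x)={\rm(I)}+{\rm(II)}+{\rm(III)},
$$
where (I) collects the terms with $t\ge t_0$, (II) those with $s\ge s_0$, and (III) those with $t<t_0$ and $s<s_0$.

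The sum (I) meets $k_0+1$ column windows, so
$$
{\rm(I)}^2\le C\ell k_0(S_1F)^2+CL^6.
$$

For (II), let $s\ge s_0$, so that $\tau(s)\le t_0$. The last $k_0+1$ column windows run on tracks whose rows are at most $s_0$. Lemma \ref{lem3.1}(ii) therefore applies to them in the row $s$, and it gives $m_1(Q_s)\ge k_0$. If $s$ lies in the $k$-th row window, counted from the last, the same lemma gives $1+m_2(Q_s)\ge k/2$. Thus $k\le2m(Q_s)/k_0$.

At most one window begins before $s_0$ and meets $[s_0,N)$. To the others we apply the Cauchy--Schwarz inequality with weights $k$, using $\sum_{k\le3n}1/k\le C\ell$. This yields
$$
{\rm(II)}^2\le C\ell(S_2F)^2+\frac{C\ell^2}{k_0}\sum_sm(Q_s)|F|_s^2+CL^6.
$$

Flatness enters in (III). We may assume that this sum is not empty. Let $R'\in\cF$ occur in it with the least row, say $s_*$. The rectangle $R_{t_0,s_0-1}(x)$ lies in $R'$ and contains a member of $\cF$. By flatness and the monotonicity of $\phi$,
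\begin{equation}\label{3.9}
\phi(t_0,s_0-1)\le\phi(t_0,s_*)+\beta.
\end{equation}
Let $i:=\lfloor\phi(t_0,s_*)/\beta\rfloor$. By \eqref{3.9}, only $F^{\le i}$, $F^{i+1}$ and $F^{i+2}$ contribute to (III).

For $s\ge s_*$ we have $\tau^i(s)\le t_0$. So the contribution of $F^{\le i}$ is exactly $\sum_{s_*\le s<s_0}F^{\le i}_s$. By \eqref{3.9} and Lemma \ref{lem3.1}(ii), at most two windows $[s,e)$ for $\cU^i$ satisfy $s_*\le s$ and $e<s_0$. Hence at most four of them meet $[s_*,s_0)$, and this contribution is at most $C\sqrt\ell\,S_2F^{\le i}+CL^3$ in modulus.

The contribution of $F^{i+1}$ is the sum of its rows $s<s_0$ minus the sum of its columns $t\ge t_0$. It is therefore controlled by \eqref{3.7} and its analogue for columns. The same applies to $F^{i+2}$.

Altogether, $F^2\le\Pi+CL^6$ with
$$
\Pi:=C\Big(\ell k_0(S_1F)^2+\frac{\ell^2}{k_0}\sum_sm(Q_s)|F|_s^2+\ell\max_i(S_2F^{\le i})^2+\sum_i(\Pi^i_1+\Pi^i_2)\Big).
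$$
We integrate the four terms against $\sg$. By flatness, \eqref{2.7} and \eqref{2.2}, the columns of $\cF$ are $C\ell$-packed. So the first term gives at most $C\ell^3k_0\cE_\sg(F)$. By \eqref{3.3} and \eqref{2.3}, the second gives at most $C\ell^5(AK/k_0)\cE_\sg(F)$.

For the third we use the Rademacher--Menshov argument. Each $F^{\le i}$ is a sum of at most $C\ell$ blocks $\sum_{i'\in\Lambda}F^{i'}$, where $\Lambda$ is a dyadic interval of integers, and each level lies in at most $C\ell$ such intervals. Applying \eqref{2.3} to every block gives at most $C\ell^4K\cE_\sg(F)$. The fourth term is covered by \eqref{3.8}. This proves (b).

\subsection*{Proof of (a)}
We first bound the number of cells by the overlap of a sparse family.

Call a track $P$ for $\cU^i$ \emph{high} if $\phi(P)\ge i\beta$. Consider the rectangles $P^+$ of the form $Q^{i+1}_s$ which lie in a high track $P=Q^i_s$ and satisfy $\phi(P^+)\ge(i+1)\beta$. Let $d(P^+)$ be the number of high tracks for $\cU^i$ that contain $P^+$. Let $\cP^i$ be the family of those $P^+$ with $d(P^+)\le L^{54}$. Since tracks have $\tau^i(s)\ge1$,
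\begin{equation}\label{3.10}
\phi(P)\le i\beta+2\ell,\qquad\phi(P^+)\le(i+1)\beta+2\ell.
\end{equation}
For any rectangle $Q$ put
$$
m_3(Q):=\sum_i\ \sum_{P^+\in\cP^i,\ P^+\subset Q}\frac{1_{P^+}}{d(P^+)}.
$$
We claim that
\begin{equation}\label{3.11}
\int_Qm_3(Q)\,\sg\le C\ell A\,\sg(Q).
\end{equation}

For $P=I\times J$, let $Y_P$ be the union of the cubes $J'\subset J$ with $\phi(I\times J')\ge(i+1)\beta$. Put
$$
E(P^+):=\{y\in P^+:\ y_2\notin Y_P,\ \mu(y)\le4\av{\mu}_{P^+}\}.
$$
By \eqref{2.6} and \eqref{3.10}, $|E(P^+)|\ge|P^+|/4$. On $E(P^+)$ we have $(i+1)\beta\le\log_2\mu<(i+2)\beta$, so sets from different levels are disjoint.

Within one level, let $y\in E(P_1^+)\cap P_2^+$, where the row of $P_1^+$ is at most that of $P_2^+$. Then $P_2^+\subset P_1$. Otherwise the first side of $P_2^+$ would contain that of $P_1$, and this would force $y_2\in Y_{P_1}$. Hence, if the sets $E(P^+)$ containing $y$ are ordered by their rows, the $k$-th has $k\le d(P^+)\le L^{54}$. It follows that $\sum1_{E(P^+)}/d(P^+)\le C\ell$, and \eqref{3.2} gives \eqref{3.11}.

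Next we show that
\begin{equation}\label{3.12}
K_i\le C\ell\Big(1+\sum_{P^+\in\cP^i}\frac{1_{P^+}(x)}{d(P^+)}\Big).
\end{equation}
Let $a_k$ be the number of tracks for $\cU^i$ through $x$ with row in $[s_k,s_{k+1})$, where $s_{K_i+1}:=N$. Then $1\le a_k\le L^{54}$. Let $k\ge6$. By \eqref{3.5} and Lemma \ref{lem3.1}(i), each of these $a_k$ tracks is high and has a rectangle $P^+\in\cP^i$ through $x$.

A high track containing this $P^+$ cannot have row less than $s_{k-3}$. If it did, Lemma \ref{lem3.1}(ii), applied in its column to the cells $k-3$, $k-2$ and $k-1$, would give $\phi(P^+)\ge i\beta+3\beta/2$, contrary to \eqref{3.10}. So the sum in \eqref{3.12} is at least
$$
\sum_{k=6}^{K_i}\frac{a_k}{a_{k-3}+a_{k-2}+a_{k-1}+a_k}.
$$
If a term is less than $1/10$, then $a_k$ is less than one third of the largest of its three predecessors. This can happen for at most $C\ell$ consecutive values of $k$, and \eqref{3.12} follows.

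Now put $\pi(Q):=m(Q)+m_0(Q)+m_3(Q)$. Define the \emph{price} of a cell of level $i$ as the least value of $\pi(Q^i_s)$ at $x$ over its active rows. We claim that
\begin{equation}\label{3.13}
\text{at most }C\ell^2z\text{ cells have price at most }z.
\end{equation}

Call such cells cheap. Fix a power of two $b\le3n$, and consider the levels whose number of cheap cells lies in $[b,2b)$. Let $i$ be the lowest of them. Take its middle cheap cell, and a rectangle $Q=Q^i_s$ that realizes the price of this cell. By \eqref{3.6}, both $1+m_1(Q)$ and $1+m_2(Q)$ are at least $cb$.

There are at most $C(1+m_1(Q)+m_2(Q))$ levels $i'\ge i$ with
$$
(i'+1)\beta\le\phi(Q)+m_1(Q)+m_2(Q).
$$
Those under consideration carry at most $Cb(1+m_1(Q)+m_2(Q))\le Cm(Q)$ cheap cells. For any higher level $i'$, every $P^+\in\cP^{i'}$ through $x$ lies in $Q$, by the monotonicity of $\phi$. Also, at most $C(1+m_0(Q))$ levels $i'\ge i$ have any cell at all. By \eqref{3.12}, the higher levels carry at most $C\ell(1+m_0(Q)+m_3(Q))$ cells. The total for this $b$ is at most $C\ell z$, and summing over $b$ proves \eqref{3.13}.

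There are at most $3n^2$ cells. By \eqref{3.13}, the reciprocals of their prices have sum at most $C\ell^3$. Apply Lemma \ref{lem3.1}(iii) to each $F^i$, and then use the Cauchy--Schwarz inequality with the prices as weights. We obtain
$$
F^2\le\Pi+CL^{10},\qquad\Pi:=C\ell^4\sum_i\sum_s\pi(Q^i_s)|F^i|_s^2.
$$
By \eqref{3.3}, \eqref{3.11} and \eqref{3.4}, $\int\Pi\,\sg\le C\ell^8A\,\cE_\sg(F)$. This proves Proposition \ref{prp2.2}, and with it Theorem \ref{thm1.3}.

\section{Proof of Theorem \ref{thm1.4}}\label{sec4}
By Theorem \ref{thm1.3}, the shifts in Proposition \ref{prp1.2} have norm at most
$$
C\kappa^2[w]_{A_2}^{5/4}(\kappa+\log[w]_{A_2})^9.
$$
This is summable against $2^{-\delta\max k}$, and (a) follows.

For (b) we construct an example on a torus of large dimension. We then move it to the plane by lacunary frequencies, as in Bourgain \cite{Bo}. Let $k$ be a large integer and put $A:=k^2$.

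\subsection*{One block}
On $\T^k$, let $T_0$ annihilate constants and multiply each other character by the product of the signs of the first and the last nonzero entries of its frequency. It is a self-adjoint contraction on $L^2$.

Let $\omega:=2\cdot1_{(-1/4,1/4)}$, and let $\tilde\omega$ be its conjugate function, which is odd. For an interval $K$ of integers in $[1,k]$ put $\nu_K(\theta):=\prod_{i\in K}\omega(\theta_i)$, with $\nu_\emptyset=1$. Let $\nu:=\nu_{[1,k]}$. Then
$$
T_0\nu=\sum_i(\omega(\theta_i)-1)-\sum_{i<i'}\tilde\omega(\theta_i)\,\nu_{(i,i')}\,\tilde\omega(\theta_{i'}).
$$

Choose $r$ with $2k\le2^r<4k$. Let $U$ be the set of those $\theta$ for which exactly one interval $K$ of $r$ integers has $\nu_K\ne0$, this interval is $(i,i')$ with $1\le i<i'\le k$, and $\tilde\omega(\theta_i)\tilde\omega(\theta_{i'})<0$. Each of the $k-r-1$ positions of $K$ contributes measure between $2^{-r-4}$ and $2^{-r-3}$.

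On the part of $U$ belonging to $(i,i')$, all terms of the double sum except the one with these indices integrate to zero, by oddness. That term contributes a fixed positive multiple of $2^r$ times the measure of the part. The single sum has $L^2$ norm $\sqrt k$. Thus
\begin{equation}\label{4.1}
c\le|U|\le\tfrac14,\qquad\int_UT_0\nu\ge ck,\qquad\nu_K\le4k\ \text{ on $U$ for every }K.
\end{equation}
We change $\omega$ on a very small set so that it becomes continuous, still with $0\le\omega\le2$ and mean one. After shrinking $U$ slightly, we may assume that $U$ is open and that \eqref{4.1} still holds.

Take a continuous function $\varphi$ with $0\le\varphi\le1_U$, and let $\psi$ be the indicator of $\{\varphi=1\}$. We choose $\varphi$ so close to $1_U$ that $\gamma:=|U|^{-1}\int\psi$ satisfies $\gamma^A\ge1/2$, and $\int\psi\,T_0\nu\ge ck$. Put
$$
\Psi:=1+\frac{\nu}{k}+\frac1{k^3}\sum_{K\ne\emptyset}\nu_K,\qquad\text{so that}\quad\int\Psi\le3.
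$$

\subsection*{The weight and the test functions}
On $(\T^k)^A$, with blocks of variables $\theta^1,\dots,\theta^A$, define $\sg_{A+1}:=1$ and
$$
\sg_j:=\frac{\varphi(\theta^j)}{|U|}\,\sg_{j+1}+\frac{1-\varphi(\theta^j)}{A\Psi(\theta^j)},
\qquad\sg:=\sg_1,\quad w:=\sg^{-1}.
$$
By convexity, $\sg_j^{-1}\le|U|\sg_{j+1}^{-1}+A\Psi(\theta^j)$. By induction, $\int\sg_j\le2$ and $\int\sg_j^{-1}\le4A$.

Let $T$ act on a character as $T_0$ in the last block on which the character depends, and let $T1=0$. With $\nu':=\nu1_{\T^k\setminus U}$, put
$$
f:=\prod_{j=1}^A\frac{\psi(\theta^j)}{|U|},
\qquad
g:=\sum_{j=1}^A\psi(\theta^1)\cdots\psi(\theta^{j-1})\,\nu'(\theta^j).
$$
Since $f=\sg$ wherever $f\ne0$, we have $\int f^2w\le1$. The terms of $g$ have disjoint supports, so $\int g^2\sg\le\int\nu^2/\Psi\le k$.

Expanding $f$ and $g$ in martingale differences along the blocks gives
$$
\int f\,Tg=\frac{\gamma^{A-1}}{|U|}\sum_{j=1}^A\int_{\T^k}\psi\,T_0(\nu'+c_j\psi),\qquad0\le c_j\le2.
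$$
Since $\|\nu-\nu'\|_2^2\le4k$, this is at least $cAk$. Subtract from $g$ its mean, which is at most $2$, and approximate. We obtain trigonometric polynomials $f$ and $g$, the latter with mean zero, such that
\begin{equation}\label{4.2}
\int f\,Tg\ge cA^{5/4}\|f\|_{L^2(w)}\|g\|_{L^2(\sg)}>0.
\end{equation}

\subsection*{Transfer to the plane}
For a large integer $\lambda$, define $\Theta:\R^2\to(\T^k)^A$ by
$$
\theta^j_i=\lambda^{jk+i}x_1+\lambda^{jk-i}x_2.
$$
Let $\zeta\ne0$ be a Schwartz function with spectrum in $(-\frac12,\frac12)^2$. For large $\lambda$,
$$
(H\otimes H)(\zeta\cdot g\circ\Theta)=-\zeta\cdot(Tg)\circ\Theta.
$$
For continuous $\Phi$, we have $\int\zeta^2\,\Phi\circ\Theta\to\|\zeta\|_2^2\int\Phi$ as $\lambda\to\infty$. So \eqref{4.2} shows that $H\otimes H$ has norm at least $cA^{5/4}$ on $L^2(w\circ\Theta)$. It remains to check that $[w\circ\Theta]_{A_2}\le CA$ for large $\lambda$.

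Fix a rectangle $I\times J$. Call the variable $\theta^j_i$ \emph{frozen} if $\lambda^{jk+i}|I|$ and $\lambda^{jk-i}|J|$ are both at most $\lambda^{-1/2}$. Call it \emph{fast} if one of them is at least $\lambda^{1/2}$. Let $\E'$ denote integration in the fast variables.

A fixed character involving a fast variable has average $O(\lambda^{-1/2})$ on $I\times J$. Hence, for continuous $\Phi$, the average of $\Phi\circ\Theta$ is at most $\max\E'\Phi+o(1)$, uniformly in the rectangle. In this maximum the frozen variables keep their values at one point of the rectangle. We must therefore show that
\begin{equation}\label{4.3}
\max\E'\sg\cdot\max\E'w\le CA.
\end{equation}

If all variables are frozen, the product equals $1$. Otherwise let $j$ be the first block that is not entirely frozen. All later blocks are fast. The frozen variables of block $j$ form an interval $K_0$, and all but at most two of its other variables are fast. We have $\sg=\alpha\sg_j+\alpha'$ with constants $\alpha,\alpha'\ge0$. So the left side of \eqref{4.3} is at most $1+\max\E'\sg_j\cdot\max\E'\sg_j^{-1}$.

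Put $z:=\max_{K\subset K_0}\nu_K$. Then $\E'\nu_K\le4z$ for all $K$, and so
$$
\E'\Psi\le1+8z/k,\qquad\Psi\ge\max(1,z/k^3),\qquad\E'\sg_j^{-1}\le2A(1+8z/k).
$$
If $z\le4k$, then $\E'\sg_j^{-1}\le CA$ and $\E'\sg_j\le C$. If $z>4k$, then $\varphi(\theta^j)=0$ by \eqref{4.1}. In that case $\sg_j\le k^3/(Az)$, and the product is at most $Ck^2=CA$. This proves \eqref{4.3}.

Finally, the norm of $H\otimes H$ is at most $C[w\circ\Theta]_{A_2}^2$, so these characteristics tend to infinity with $k$. The proof is complete.

\end{document}
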